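\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\osum}{\sideset{}{'}\sum}

\begin{document}
\title{Determinants on Holomorphic Discrete Series,\\ Cusp Forms and Trace Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice of $PSL(2,\mathbb{R})$. The coherent states on an orbit of $\Gamma$ have a Gram operator $G$, which lies in a twisted group von Neumann algebra. We compute its Fuglede--Kadison determinant in closed form at the critical weight, for every lattice and every orbit. For $PSL(2,\mathbb{Z})$ and weight $13$, the determinant is the norm of the cusp form of weight $26$:
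\[
\Det G(z)=2\,(4\pi)^{12}e^{144\zeta'(-1)}\prod_{k=1}^{12}k^{1-k/6}\cdot y^{13}\,|E_4^2E_6\Delta(z)| .
\]
If $\Gamma$ is torsion-free, we deduce that every left order on $\Gamma$ gives a cyclic trace vector, namely the extremal function of the negative half of an orbit. Thus the left order method of V.~Jones extends to the critical weight. For $\Gamma(2)$, the value of this vector at its base point is an explicit multiple of $\eta^6$. The proofs rest on an exact formula for the determinant of $T_f^*T_f$, where $T_f$ is multiplication by an automorphic form. On compact quotients of arbitrary bounded symmetric domains, we show that the determinant of the Koszul complex of automorphic forms is proportional to the modulus of their resultant.
\end{abstract}

\tableofcontents

\section{Introduction}

The restriction of a holomorphic discrete series representation to a lattice $\Gamma$ is a module of finite dimension over the von Neumann algebra of $\Gamma$. Multiplication by a cusp form $f$ is a morphism $T_f$ between two such modules \cite{GHJ}. F.~R\u{a}dulescu \cite{Ra} showed that the operators $T_g^*T_f$ generate the commutant of $PSL(2,\mathbb{Z})$, and J.~Yang \cite{Y} extended this theory to lattices of Hermitian Lie groups. The aim, as V.~Jones explains in \cite{J}, is to connect $\mathrm{II}_1$ factors with the arithmetic of modular forms.

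The isomorphism class of the factor cannot do this for Fuchsian groups. By recent work of OpenAI \cite{OA} and D.~Shlyakhtenko \cite{Sh}, all torsion-free lattices of $PSL(2,\mathbb{R})$ have the same group factor. So one has to study individual operators. In this paper we compute their Fuglede--Kadison determinants.

Let $\mu$ be the hyperbolic area on the unit disk $\D$, let $\Gamma$ be a lattice of $PSL(2,\mathbb{R})$ acting on $\D$, and put $v=\mu(\Gamma\backslash\D)$. For real $s>1$, the weighted Bergman space $H_s$ has von Neumann dimension $d_sv$, where $d_s=\frac{s-1}{4\pi}$. We write $k_z\in H_s$ for the normalized reproducing kernel, or coherent state, at $z$.

\begin{theorem}[V.~Jones \cite{J}; see also \cite{Pe,KL}]\label{tJ}
Suppose $z$ has trivial stabilizer. A non-zero function in $H_s$ vanishing on $\Gamma z$ exists if and only if $s>1+4\pi/v$.
\end{theorem}

At the critical weight $s=1+4\pi/v$ the dimension is $1$. Hence there is a cyclic trace vector, that is, a function whose $\Gamma$-orbit is an orthonormal basis. Problem~1 of \cite{J} asks to find one. Above the critical weight, Jones constructed (non-cyclic) trace vectors from a left order on $\Gamma$ and a function vanishing on an orbit. He observed that Theorem \ref{tJ} rules out this construction at the critical weight. Trace vectors for $PSL(2,\mathbb{Z})$ are the subject of the recent papers of L.~D.~Abreu \cite{Ab} and of N.~Diamantis and L.~Rolen \cite{DR}.

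Let $Z\subset\D$ be a non-empty finite union of orbits. We write $\sum'_{w\in Z}$ for a sum over representatives of the orbits, each with weight $1/|\Gamma_w|$. Put
\[
r=\osum_{w\in Z}1,\qquad p=\frac{4\pi r}{v},\qquad G_s(Z)=\bigl(\langle k_w,k_z\rangle\bigr)_{z,w\in Z}.
\]
The Gram operator $G_s(Z)$ lies in a finite von Neumann algebra with a trace $\Tr_\Gamma$, and $\Det G_s(Z)=\exp\Tr_\Gamma\log G_s(Z)$. The critical weight of $Z$ is $1+p$. Let $g(z,w)$ be the Green function of $\Gamma\backslash\D$ with mean zero (Section \ref{sgreen}). The potential and the energy of $Z$ are
\[
U_Z(z)=\osum_{w\in Z}g(z,w),\qquad 
E(Z)=\osum_{w\in Z}\ \lim_{z\to w}\Bigl(U_Z(z)-\log\Bigl|\frac{z-w}{1-\bar wz}\Bigr|\Bigr).
\]
Finally, let $\ell(x)$ be the logarithm of Euler's Gamma function, and put
\[
\kappa(x)=x+\ell(x)-(x-1)\ell'(x).
\]

\begin{theorem}[Main Theorem I]\label{tI}
For every lattice $\Gamma$, with or without cusps and torsion, and every $Z$,
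\[
\log\Det G_{1+p}(Z)=E(Z)-\frac{v}{4\pi}\int_1^{1+p}\kappa(x)\,dx .
\]
In particular, the determinant is not zero.
\end{theorem}

For the modular group and its principal congruence subgroup $\Gamma(2)\cong\mathbb{F}_2$, the right side is given by a cusp form.

\begin{corollary}\label{cmod}
Let $z=x+iy$ be a point of the upper half-plane with trivial stabilizer in $\Gamma$.
\begin{enumerate}
\item If $\Gamma=PSL(2,\mathbb{Z})$, then
\[
\Det G_{13}(\Gamma z)=2\,(4\pi)^{12}e^{144\zeta'(-1)}\prod_{k=1}^{12}k^{1-k/6}\cdot y^{13}\,|E_4(z)^2E_6(z)\Delta(z)| .
\]
\item If $\Gamma=\Gamma(2)$, then
$\Det G_{3}(\Gamma z)=2^{17/3}\pi^2e^{24\zeta'(-1)}\,y^3|\eta(z)|^{12}$.
\end{enumerate}
\end{corollary}

The Euclidean analogue is classical. For Gaussian coherent states on a lattice of critical density and shape $\tau$, the determinant is $\sqrt{2\,\mathrm{Im}\,\tau}\,|\eta(\tau)|^2$. There the Gram operator is diagonalized by Fourier series, which are not available for a Fuchsian group.

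A torsion-free lattice is a free group or an orientable surface group, so it has left-invariant orders. Since the determinant is positive, half of an orbit is still contained in a zero set at the critical weight. This suffices for the left order method.

\begin{theorem}[Main Theorem II]\label{tII}
Let $\Gamma$ be torsion-free, let $<$ be any left-invariant order on $\Gamma$, and let $s=1+4\pi/v$ and $z\in\D$. Let $\psi$ be the projection of $k_z$ onto the space of functions in $H_s$ that vanish on $\{\gamma z\mid\gamma<1\}$. Then
\[
\|\psi\|^2=\Det G_s(\Gamma z)>0,
\]
and the $\Gamma$-orbit of $\Psi=\psi/\|\psi\|$ is an orthonormal basis of $H_s$. In this basis, multiplication by any bounded holomorphic function is triangular.
\end{theorem}

Take for example $\Gamma(2)$ on the upper half-plane, with the norm $\|\varphi\|^2=\frac1{2\pi}\int|\varphi|^2y\,dxdy$. Then for every left order,
\[
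|\Psi(z)|=2^{17/6}\pi\,e^{12\zeta'(-1)}\,|\eta(z)|^6 .
\]

Main Theorem I is the limiting case $m\to1$ of a formula for the operators $T_f^*T_f$ of \cite{GHJ,Ra,Y}. By an automorphic form of real weight $p$ we mean a holomorphic function $f$ on $\D$ such that $u_f(z)=|f(z)|(1-|z|^2)^{p/2}$ is $\Gamma$-invariant. Suppose $f$ has simple zeros, its zero set is $Z$, and $\log u_f\in L^2(\Gamma\backslash\D)$. The last condition says that $f$ has neither a zero nor a pole at any cusp. Every $Z$ arises in this way.

\begin{theorem}\label{tT}
For $m>1$, let $T_f\colon H_m\to H_{m+p}$ be multiplication by $f$ on its maximal domain. Then
\[
\Tr_\Gamma\log(T_f^*T_f)=2d_m\int_{\Gamma\backslash\D}\log u_f\,d\mu-E(Z)+\frac{v}{4\pi}\int_m^{m+p}\kappa(x)\,dx+\log\Det G_{m+p}(Z).
\]
\end{theorem}

By the Schur test, the last term is exponentially small as $m\to\infty$. So this is a strong Szeg\H{o} theorem with an exact remainder.

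The proof has two steps. First, the difference of the two logarithmic determinants, corrected by $E(Z)$, is additive in $Z$. Second, for a subgroup of large index, $Z$ splits into many sparse orbits. If the covers have a uniform spectral gap, each sparse orbit contributes asymptotically as much as a single zero in the disk, which is an explicit series. The integral of $\kappa$ arises as a limit of Riemann sums.

The additivity is modeled on Faltings' volumes on the determinant of cohomology \cite{Fa} and on the behavior of Quillen metrics in exact sequences \cite{BGS}. Holomorphic $L^2$-torsion was studied in \cite{CFM}. For a finite set of zeros, related regularized determinants appear in the work of A.~Bufetov and Y.~Qiu \cite{BQ}. Main Theorem II combines Main Theorem I with Jones's use of orders and with the Szeg\H{o} theorem of Helson--Lowdenslager, Arveson and Labuschagne \cite{HL,Ar,La}.

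In higher dimension we prove less. For cocompact lattices of an arbitrary Hermitian Lie group, Theorem \ref{tK} identifies the determinant of the Koszul complex of the operators $T_f$ with a resultant, up to a constant that we do not evaluate.

Section 2 recalls the modules and their determinants. Section 3 proves the additivity, and Section 4 proves Theorems \ref{tT} and \ref{tI}. Section 5 treats the modular group. Section 6 constructs the trace vectors, and Section 7 deals with general bounded symmetric domains.

\section{The Holomorphic Discrete Series and Determinants}

\subsection{The modules and their traces}

We have $d\mu=4(1-|z|^2)^{-2}dxdy$. The space $H_s$ consists of the holomorphic functions with
\[
\|\varphi\|^2=d_s\int_\D|\varphi(z)|^2(1-|z|^2)^s\,d\mu(z)<\infty .
\]
The unit vectors $k_w(z)=(1-|w|^2)^{s/2}(1-\bar wz)^{-s}$ satisfy $\langle\varphi,k_w\rangle=\varphi(w)(1-|w|^2)^{s/2}$.

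The group acts projectively by $L_s(\gamma^{-1})\varphi=(\gamma')^{s/2}\,\varphi\circ\gamma$, and $L_s(\gamma)k_w$ is a scalar multiple of $k_{\gamma w}$. This makes $H_s$ a module over a twisted von Neumann algebra of $\Gamma$, which is a $\mathrm{II}_1$ factor. If $\F$ is a fundamental domain, the canonical trace on the commutant is
\begin{equation}\label{etr}
\Tr_\Gamma(A)=d_s\int_\F\langle Ak_z,k_z\rangle\,d\mu(z);
\end{equation}
see \cite{GHJ,Ra,J,Y}.

The commutant and its trace do not change if the $L_s(\gamma)$ are multiplied by scalars of modulus one. If $f$ is an automorphic form of weight $p$, then $(\gamma')^{p/2}f\circ\gamma$ is such a scalar times $f$. We always choose the scalars on $H_{s-p}$ so that multiplication by $f$ intertwines the actions on $H_{s-p}$ and $H_s$.

The set $Z$ is uniformly separated. By the sub-mean value inequality, the restriction map
\[
R_Z\colon H_s\to\ell^2(Z),\qquad R_Z\varphi=(\langle\varphi,k_w\rangle)_{w\in Z},
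\]
is bounded, locally uniformly in $s>1$. We have $R_ZR_Z^*=G_s(Z)$. Let $\Gamma$ permute the basis $(\delta_w)$ of $\ell^2(Z)$, with the phases that make $R_Z$ an intertwiner. This module has dimension $r$, and the canonical trace on its commutant is $\Tr_\Gamma(A)=\sum'_{w\in Z}\langle A\delta_w,\delta_w\rangle$.

Passing to a subgroup of finite index multiplies all these traces by the index.

\subsection{The Fuglede--Kadison determinant}

For a bounded intertwiner $B$ between modules of the same finite dimension, put
\[
\Det B=\exp\Tr_\Gamma\log|B|\in[0,\infty).
\]
Then $\Det B^*=\Det B$ and $\Det(BC)=\Det B\cdot\Det C$. If $B$ is block triangular, and each diagonal block acts between modules of equal dimension, then $\Det B$ is the product of the determinants of the diagonal blocks \cite{FK,Bw}.

Let $H$ be a closed subspace of some $L^2(\nu)$ and let $a>0$ be measurable. If the closed form $\int a|\varphi|^2d\nu$ is densely defined on $H$, we call its self-adjoint operator the \emph{compression} of $a$ to $H$. We need the following form of Jensen's operator inequality.

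\begin{lemma}\label{ljensen}
Let $T$ be the compression of $a$ to $H$, and let $\varphi\in H$ satisfy $\int(\log a)^-|\varphi|^2d\nu<\infty$. Then $\langle(\log T)\varphi,\varphi\rangle\geq\int(\log a)|\varphi|^2d\nu$.
\end{lemma}
\begin{proof}
For $t>0$,
\[
\langle(T+t)^{-1}\varphi,\varphi\rangle=\sup_{\xi\in H}\Bigl(2\,\mathrm{Re}\langle\varphi,\xi\rangle-\int(a+t)|\xi|^2d\nu\Bigr)\leq\int\frac{|\varphi|^2}{a+t}\,d\nu .
\]
Now integrate, using
\begin{equation}\label{elog}
\log x=\int_0^\infty\Bigl(\frac1{1+t}-\frac1{x+t}\Bigr)dt .\qedhere
\end{equation}
\end{proof}

\section{Division by Automorphic Forms and Additivity}

\subsection{Green functions}\label{sgreen}

Let $\nabla^2$ be the hyperbolic Laplacian. Then $\nabla^2\log(1-|z|^2)=-1$ and $\nabla^2\log|z|=2\pi\delta_0$, where Dirac masses are taken relative to $\mu$. Zero is an isolated simple eigenvalue of $\nabla^2$ on $L^2(\Gamma\backslash\D)$. The Green function $g(\cdot,w)$ is the unique element of $L^2(\Gamma\backslash\D)$ with mean zero and
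\[
\nabla^2g(\cdot,w)=2\pi\sum_{\gamma\in\Gamma}\delta_{\gamma w}-\frac{2\pi}{v}.
\]
It is symmetric in its two variables \cite{Iw}.

Thus $U_Z$ is the unique square-integrable invariant function with mean zero and
\[
\nabla^2U_Z=2\pi\sum_{w\in Z}\delta_w-\frac p2 .
\]
Passing to a subgroup of finite index leaves $p$ and $U_Z$ unchanged and multiplies $E(Z)$ by the index. Since $\D$ is simply connected, $U_Z=\log u_f$ for an automorphic form $f=f_Z$ of weight $p$ with simple zeros exactly on $Z$. The forms of Theorem \ref{tT} are the non-zero scalar multiples of $f_Z$.

Consider a horoball at a cusp that does not meet $Z$, written as $\{y>y_0\}$ in a half-plane coordinate. There $U_Z-\frac p2\log y$ is harmonic, periodic and square-integrable on the cusp. Its Fourier expansion therefore has no growing terms, and
\begin{equation}\label{ecusp}
U_Z-\tfrac p2\log y\quad\text{is bounded as }y\to\infty .
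\end{equation}

\subsection{The division operator}

Choose $\varepsilon>0$ such that the hyperbolic disks of radius $2\varepsilon$ about the points of $Z$ are disjoint. The circular means of $|\varphi|^2$ increase with the radius. So the integral over each disk of radius $\varepsilon$ is controlled by the integral over the surrounding annulus. For every holomorphic $\varphi$ this gives
\begin{equation}\label{eann}
\int_\D|\varphi|^2(1-|z|^2)^m\,d\mu\leq C\int_{\dist(z,Z)\geq\varepsilon}|\varphi|^2(1-|z|^2)^m\,d\mu ,
\end{equation}
where $C$ depends only on $\varepsilon$ and an upper bound for $m\geq1$.

Let $m>1$ and $s=m+p$, and let $N_s(Z)=\ker R_Z\subset H_s$.

\begin{lemma}\label{ldiv}
The map $Q_Z\varphi=\varphi/f_Z$ is a bounded injective intertwiner from $N_s(Z)$ to $H_m$, and its norm stays bounded as $m\to1$. Moreover, $N_s(Z)$ has dimension $d_mv$ and $N_s(Z)^\perp$ has dimension $r$.
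\end{lemma}
\begin{proof}
By \eqref{ecusp}, $U_Z$ is bounded below on $\{\dist(z,Z)\geq\varepsilon\}$. The norm bound follows from \eqref{eann} applied to $\varphi/f_Z$. As $Q_Z$ is injective, $\dim N_s(Z)\leq d_mv$. As $R_Z$ is injective on $N_s(Z)^\perp$, this space has dimension at most $r$. The two dimensions add up to $d_sv=d_mv+r$, so both bounds are equalities.
\end{proof}

In particular $Q_Z$ has dense range, and its inverse is $T_{f_Z}$. If $T$ is the compression of $e^{2U_Z}$ to $H_m$, then
\begin{equation}\label{eQ}
(Q_ZQ_Z^*)^{-1}=T_{f_Z}^*T_{f_Z}=\frac{d_s}{d_m}\,T .
\end{equation}
We write $\Det R_Z$ for the determinant of $R_Z$ restricted to $N_s(Z)^\perp$, so that $(\Det R_Z)^2=\Det G_s(Z)$. Define
\[
\Phi_\Gamma(m,Z)=2\log\Det Q_Z+\log\Det G_{m+p}(Z)-E(Z)\in[-\infty,\infty).
\]

\begin{proposition}\label{padd}
Let $Z$ be the disjoint union of invariant sets $Z_1,Z_2$ with weights $p_1,p_2$. Then
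\[
\Phi_\Gamma(m,Z)=\Phi_\Gamma(m+p_2,Z_1)+\Phi_\Gamma(m,Z_2).
\]
\end{proposition}
\begin{proof}
We may take $f_Z=f_{Z_1}f_{Z_2}$. Put $s=m+p_1+p_2$ and
\[
N=N_s(Z),\qquad N_1=N_s(Z_1),\qquad M=N_1\ominus N,\qquad N'=N_{m+p_2}(Z_2).
\]
By Lemma \ref{ldiv}, $N$ and $N'$ have the same dimension, and so do $M$, $N'^\perp$ and $\ell^2(Z_2)$. Let $R_1,R_2$ be the restriction maps from $H_s$ to $Z_1,Z_2$. Let $R'$ be the restriction map from $H_{m+p_2}$ to $Z_2$.

The map $R_Z\colon M\oplus N_1^\perp\to\ell^2(Z_2)\oplus\ell^2(Z_1)$ sends $M$ into $\ell^2(Z_2)$. Hence
\[
\Det R_Z=\Det(R_2|_M)\cdot\Det R_1 .
\]
The map $Q_{Z_1}\colon N\oplus M\to N'\oplus N'^\perp$ sends $N$ into $N'$. If $B\colon N\to N'$ and $C\colon M\to N'^\perp$ are its diagonal blocks, then
\[
\Det Q_{Z_1}=\Det B\cdot\Det C,\qquad Q_Z=Q_{Z_2}B,\qquad R_2|_M=DR'C .
\]
Here $D$ is diagonal on $\ell^2(Z_2)$, with entries $f_{Z_1}(w)(1-|w|^2)^{p_1/2}$ of modulus $e^{U_{Z_1}(w)}$. Therefore
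\[
\Det Q_Z\cdot\Det R_Z=\Det D\cdot(\Det Q_{Z_1}\cdot\Det R_1)\cdot(\Det Q_{Z_2}\cdot\Det R').
\]
Finally, the symmetry of $g$ gives
\[
E(Z)-E(Z_1)-E(Z_2)=2\osum_{w\in Z_2}U_{Z_1}(w)=2\log\Det D .\qedhere
\]
\end{proof}

\section{The Determinant Formulas}

\subsection{Green functions of large covers}

We use a theorem of Long, Lubotzky and Reid \cite{LLR}. Every finitely generated non-elementary Kleinian group $\Gamma$ has normal subgroups $\Gamma_n$ of finite index with two properties: each $\gamma\neq1$ lies in only finitely many $\Gamma_n$, and the Cayley graphs of the groups $\Gamma/\Gamma_n$ are expanders.

Fix such a sequence for our lattice. As $\Gamma$ has finitely many conjugacy classes of torsion elements, we may assume that the $\Gamma_n$ are torsion-free. The surfaces $X_n=\Gamma_n\backslash\D$ have a uniform spectral gap: there is $\lambda_0>0$ such that $-\nabla^2\geq\lambda_0$ on the functions of mean zero on every $X_n$. This is the standard comparison of \cite{Br}. One applies the Poincar\'e inequality to each pair of adjacent translates of a fundamental polygon of $\Gamma$, and the expander inequality to the means over these translates.

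Fix a point of $\D$, which we move to $0$ by conjugating $\Gamma$. Let $\F_n$ be the Dirichlet domain of $\Gamma_n$ centered at $0$. It contains any given compact set when $n$ is large. Put $v_n=\mu(X_n)$, $p_n=4\pi/v_n$ and $Z_n=\Gamma_n0$. Let $U_n$, $f_n$ and $E_n$ be the potential, the form and the energy of $Z_n$ relative to $\Gamma_n$. Put
\[
W(t)=e^{2t}-1-2t\geq0 .
\]

\begin{lemma}\label{lgreen}
There are constants $C,\varepsilon>0$, independent of $n$, such that the following hold for large $n$.
\begin{enumerate}
\item $U_n-\log|z|\to0$ locally uniformly on $\D$. In particular, $E_n\to0$.
\item $e^{2U_n}\leq C(1-|z|^2)^{-p_n}$ on $\D$, and $U_n\geq-C$ where $\dist(z,Z_n)\geq\varepsilon$.
\item $\int_{\F_n}W(U_n)\,d\mu\to\int_\D W(\log|z|)\,d\mu<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\chi_R$ be $\log|z|$, cut off smoothly between the hyperbolic radii $R$ and $R+1$. The function $\log|z|$ and its gradient are $O(e^{-\dist(0,z)})$ at infinity. Hence $\nabla^2\chi_R=2\pi\delta_0+h_R$, where
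\[
\|h_R\|_2+\bigl\|\chi_R-\log|z|\bigr\|_2=O(e^{-R/2}).
\]
For large $n$ the support of $\chi_R$ lies inside $\F_n$, and we regard $\chi_R$ as a function on $X_n$. Then $U_n-\chi_R$ is smooth and square-integrable. Its Laplacian is $-h_R-p_n/2$ and its mean is $O_R(1/v_n)$. The spectral gap gives
\[
\|U_n-\chi_R\|_{L^2(X_n)}\leq\lambda_0^{-1}\|h_R\|_2+O_R(v_n^{-1/2}).
\]
Letting $n\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{eL2}
1_{\F_n}U_n\to\log|z|\quad\text{in }L^2(\D,\mu).
\end{equation}
On any fixed disk, $U_n-\log|z|-\frac{p_n}2\log(1-|z|^2)$ is harmonic for large $n$. So the convergence is locally uniform.

(2) Choose a $\Gamma$-invariant family of disjoint horoballs at the cusps of $\Gamma$. Choose it and $\varepsilon$ so that the disks of radius $2\varepsilon$ about the points of $\Gamma0$ are disjoint and miss the horoballs. Let $b(z)$ be the distance from $z$ to the complement $K$ of the horoballs. Thus $b=\log(y/y_0)$ on a horoball $\{y>y_0\}$.

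Since $\Gamma\backslash K$ is compact, a disk of radius $\varepsilon$ centered in $K$ maps to $X_n$ with multiplicity bounded independently of $n$. The mean value property and \eqref{eL2} therefore bound $|U_n|$ uniformly on $K\cap\{\dist(z,Z_n)\geq\varepsilon\}$. On each horoball, $U_n-\frac{p_n}2b$ is harmonic and bounded by \eqref{ecusp}, so the maximum principle applies. We get
\[
\bigl|U_n-\tfrac{p_n}2b\bigr|\leq C_0\quad\text{where }\dist(z,Z_n)\geq\varepsilon .
\]
By (1), after increasing $C_0$, the bound $U_n\leq C_0+\frac{p_n}2b$ holds everywhere. It remains to note that $e^{b(z)}\leq e^{\dist(0,z)}\leq4/(1-|z|^2)$.

(3) Where $U_n>C_0+1$, we have $b>2/p_n$ and $W(U_n)\leq e^{2C_0+p_nb}$. The integral over this part of $\F_n$ is at most a constant times
\[
v_n\int_{2/p_n}^\infty e^{(p_n-1)t}\,dt ,
\]
which tends to $0$. Elsewhere $W(U_n)\leq C_1U_n^2$. The claim follows from (1), \eqref{eL2} and the generalized dominated convergence theorem.
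\end{proof}

\subsection{The contribution of a sparse orbit}

\begin{proposition}\label{psparse}
$\Phi_{\Gamma_n}(m,Z_n)\to-\kappa(m)$, uniformly for $m$ in compact subsets of $(1,\infty)$.
\end{proposition}
\begin{proof}
It suffices to treat a sequence $m_n\to m>1$. Put $s_n=m_n+p_n$. We know that $E_n\to0$. The function $(1-|z|^2)^a$ is $\mu$-integrable for $a>1$, so Lemma \ref{lgreen}(1),(2) justify dominated convergence in the integrals over $\D$ in Steps 1 and 3.

\emph{Step 1: the Gram operator.} Let $G=G_{s_n}(Z_n)$ and $\varphi_n(z)=f_n(z)/(f_n'(0)z)$. In $H_{s_n}$,
\[
\|\varphi_n\|^2=d_{s_n}e^{-2E_n}\int_\D e^{2U_n}|z|^{-2}(1-|z|^2)^{m_n}d\mu\longrightarrow d_m\int_\D(1-|z|^2)^md\mu=1 .
\]
Since $R_{Z_n}\varphi_n=\delta_0$, we have $\|G^{-1/2}\delta_0\|\leq\|\varphi_n\|$. The trace $\Tr_{\Gamma_n}$ is the vector state of $\delta_0$, and $\langle G\delta_0,\delta_0\rangle=1$. By concavity of the logarithm,
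\[
-\log\|\varphi_n\|^2\leq\log\Det G\leq0 .
\]
So $\log\Det G\to0$.

\emph{Step 2: the division operator.} Let $T_n$ be the compression of $e^{2U_n}$ to $H_{m_n}$. By \eqref{eQ},
\[
-2\log\Det Q_{Z_n}=\frac{m_n-1}{p_n}\log\Bigl(1+\frac{p_n}{m_n-1}\Bigr)+\Tr_{\Gamma_n}\log T_n .
\]
The first term tends to $1$. It remains to show that $\Tr_{\Gamma_n}\log T_n\to\kappa(m)-1$.

Let $B_ma(z)=d_m\int_\D a(w)|\langle k_z,k_w\rangle|^2d\mu(w)$ be the Berezin transform of weight $m$. Its kernel is symmetric, invariant and stochastic. So $B_m$ preserves integrals over $\D$, and also integrals of $\Gamma_n$-invariant functions over $\F_n$. Put
\[
I_n(z)=\langle(T_n-1-\log T_n)k_z,k_z\rangle .
\]
Lemma \ref{ljensen} gives
\begin{equation}\label{edom}
0\leq I_n\leq B_{m_n}\bigl(W(U_n)\bigr).
\end{equation}
Since $U_n$ has mean zero, \eqref{etr} gives
\begin{equation}\label{esplit}
\Tr_{\Gamma_n}\log T_n=d_{m_n}\int_{\F_n}\bigl(W(U_n)-I_n\bigr)\,d\mu .
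\end{equation}

\emph{Step 3: local convergence.} The compressions of $|z|^2$ and $\log|z|^2$ to $H_m$ are diagonal in the basis $(z^j)_{j\geq0}$. By the Beta integral, their eigenvalues are
\[
t_j=\frac{j+1}{j+m}\qquad\text{and}\qquad l_j=\ell'(j+1)-\ell'(j+m).
\]
Let $S_m$ be the first of these operators, and put $I(z)=\langle(S_m-1-\log S_m)k_z,k_z\rangle$. We claim that $I_n\to I$ pointwise, and boundedly on compact sets.

Fix $z$ and $t>0$, and put $\xi_n=(S_{m_n}+t)^{-1}k_z$. Its Taylor coefficients are those of $k_z$ multiplied by numbers at most $1/t$. So the $\xi_n$ are uniformly bounded functions on $\D$. Consequently
\[
\|(T_n+t)\xi_n-k_z\|^2\leq C\int_\D\bigl(e^{2U_n(w)}-|w|^2\bigr)^2(1-|w|^2)^{m_n}d\mu(w)\longrightarrow0 .
\]
Hence $\langle(T_n+t)^{-1}k_z,k_z\rangle\to\langle(S_m+t)^{-1}k_z,k_z\rangle$. Also $\langle T_nk_z,k_z\rangle\to\langle S_mk_z,k_z\rangle$, boundedly on compact sets.

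By Lemma \ref{lgreen}(2) and \eqref{eann}, we have $T_n\geq c>0$ uniformly in $n$. For $x\geq c$, the integrand of \eqref{elog} is at most $(x+1)/((1+t)(c+t))$ in modulus. Dominated convergence in $t$ proves the claim.

\emph{Step 4: convergence of the trace.} Let $\Omega\subset\D$ be compact. By \eqref{edom}, Lemma \ref{lgreen}(3) and Fatou's lemma,
\begin{align*}
\limsup_n\int_{\F_n\setminus\Omega}I_n\,d\mu
&\leq\limsup_n\Bigl(\int_{\F_n}W(U_n)\,d\mu-\int_\Omega B_{m_n}(W(U_n))\,d\mu\Bigr)\\
&\leq\int_{\D\setminus\Omega}B_m\bigl(W(\log|z|)\bigr)\,d\mu .
\end{align*}
The right side is small for large $\Omega$. With Step 3, this gives $\int_{\F_n}I_n\,d\mu\to\int_\D I\,d\mu$.

The ordinary trace of a positive operator $A$ on $H_m$ is $d_m\int_\D\langle Ak_z,k_z\rangle d\mu$. So \eqref{esplit} converges to
\[
\sum_{j\geq0}(t_j-1-l_j)-\sum_{j\geq0}(t_j-1-\log t_j)=\sum_{j\geq0}(\log t_j-l_j).
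\]
By induction, $\sum_{j<N}\ell'(a+j)=(a+N-1)\ell'(a+N)-(a-1)\ell'(a)-N$. With Stirling's formula we find
\begin{align*}
\sum_{j<N}\log t_j&=\ell(m)-(m-1)\log N+o(1),\\
-\sum_{j<N}l_j&=(m-1)\bigl(\log N+1-\ell'(m)\bigr)+o(1).
\end{align*}
The series therefore equals $\kappa(m)-1$.
\end{proof}

\subsection{Proofs of the formulas}

\begin{proof}[Proof of Theorem \ref{tT}]
The set $Z$ is a union of $N=[\Gamma:\Gamma_n]\,r$ orbits of $\Gamma_n$, each of weight $p_n=p/N$. Each of them is a $\Gamma$-translate of $\Gamma_nw$, where $w$ is one of finitely many fixed representatives of $\Gamma\backslash Z$. Since $\Gamma_n$ is normal, such a translation does not change $\Phi_{\Gamma_n}$. Propositions \ref{padd} and \ref{psparse} give
\[
[\Gamma:\Gamma_n]\,\Phi_\Gamma(m,Z)=\Phi_{\Gamma_n}(m,Z)=-\sum_{j=0}^{N-1}\kappa\Bigl(m+\frac{jp}N\Bigr)+o(N).
\]
Divide by $[\Gamma:\Gamma_n]$ and let $n\to\infty$. As $r/p=v/4\pi$, we obtain
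\begin{equation}\label{emain}
2\log\Det Q_Z+\log\Det G_{m+p}(Z)=E(Z)-\frac v{4\pi}\int_m^{m+p}\kappa(x)\,dx .
\end{equation}
In particular, both terms on the left are finite. By \eqref{eQ}, this is the theorem for $f=f_Z$. Replacing $f$ by $cf$ adds $2d_mv\log|c|$ to both sides of the asserted formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tI}]
We let $m\downarrow1$ in \eqref{emain}. Put $s=m+p$ and $s_0=1+p$.

We first show that $\log\Det Q_Z\to0$. By Lemma \ref{ldiv}, $\log\Det Q_Z\leq Cd_mv$, which tends to $0$. For the lower bound, note that $Q_Z^*Q_Z$ is $d_m/d_s$ times the compression of $e^{-2U_Z}$ to $N_s(Z)$. Let $P$ be the projection onto $N_s(Z)$, and put $\beta(z)=d_s\|Pk_z\|^2$. Then $0\leq\beta\leq d_s$ and $\int_\F\beta\,d\mu=d_mv$. Apply Lemma \ref{ljensen} to the vectors $Pk_z$ and integrate over $\F$, using the symmetry of $|\langle Pk_z,k_w\rangle|^2$. This gives
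\begin{align*}
2\log\Det Q_Z&\geq d_mv\log\frac{d_m}{d_s}-2\int_\F U_Z^+\,\beta\,d\mu\\
&\geq d_mv\log\frac{d_m}{d_s}-2\|U_Z\|_2\,(d_sd_mv)^{1/2},
\end{align*}
which also tends to $0$.

It remains to show that $\Det G_s(Z)\to\Det G_{s_0}(Z)$ as $s\downarrow s_0$. We omit $Z$ from the notation. The operators $G_s$ are uniformly bounded, and their columns converge in $\ell^2$ by dominated convergence. So $G_s\to G_{s_0}$ strongly, and $\Det(G_s+t)\to\Det(G_{s_0}+t)$ for each $t>0$. Hence $\limsup\Det G_s\leq\Det G_{s_0}$.

The other direction is a version of Oppenheim's inequality. The kernel $(1-\bar wz)^{-(s-s_0)}$ is positive definite. Let $e_w$ be the normalized kernel vectors of its Hilbert space, and define an isometry by $J\delta_w=\delta_w\otimes e_w$. Then $G_s=J^*(G_{s_0}\otimes1)J$. By operator concavity,
\[
\log(G_s+t)\geq J^*\bigl(\log(G_{s_0}+t)\otimes1\bigr)J .
\]
The right side has the same diagonal entries as $\log(G_{s_0}+t)$. Summing these entries and letting $t\to0$, we get $\Det G_s\geq\Det G_{s_0}$.
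\end{proof}

\section{An Example on the Modular Group}

We prove Corollary \ref{cmod}. Here we work on the upper half-plane, where the pseudo-hyperbolic distance in the definition of $E(Z)$ is $|z-w|/|z-\bar w|$. We write $y=\mathrm{Im}\,z$ and $y'=\mathrm{Im}\,w$.

Raabe's formula states that $\int_k^{k+1}\ell(x)\,dx=\frac12\log2\pi+k\log k-k$. Integrating by parts, we get for every positive integer $p$
\begin{equation}\label{eraabe}
\frac1p\int_1^{1+p}\kappa(x)\,dx=-\frac p2+\log2\pi+\sum_{k=1}^p\Bigl(\frac{2k}p-1\Bigr)\log k .
\end{equation}

\subsection{The group $PSL(2,\mathbb{Z})$}

Here $v=\pi/3$, and a free orbit has $p=12$. The Green function is
\[
g(z,w)=\log|j(z)-j(w)|+\log\bigl(y^6|\Delta(z)|\bigr)+\log\bigl(y'^6|\Delta(w)|\bigr)+c
\]
for a constant $c$. Indeed, both sides are symmetric, are square-integrable in $z$, and have the same Laplacian.

To find $c$, consider the kernel of $(-\nabla^2+t(t-1))^{-1}$. Near $t=1$ it equals
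\[
\frac1{v\,t(t-1)}-\frac{g(z,w)}{2\pi}+O(t-1).
\]
For large $y$, its constant Fourier coefficient in $z$ is $y^{1-t}\mathcal{E}(w,t)/(2t-1)$, where $\mathcal{E}$ is the real analytic Eisenstein series \cite[Chapter 5]{Iw}. Kronecker's limit formula reads
\[
\mathcal{E}(w,t)=\frac3\pi\Bigl(\frac1{t-1}+2-24\zeta'(-1)-2\log4\pi-\log\bigl(y'|\eta(w)|^4\bigr)\Bigr)+O(t-1).
\]
Comparing the constant terms at $t=1$ and letting $y\to\infty$, we find
\[
c=144\zeta'(-1)+12\log4\pi-6 .
\]
Since $j'=-2\pi i\,E_4^2E_6/\Delta$, the energy of the orbit is
\[
E(\Gamma z)=\log\bigl(4\pi y^{13}|E_4^2E_6\Delta(z)|\bigr)+c .
\]
Theorem \ref{tI} and \eqref{eraabe} now give the first formula.

\subsection{The group $\Gamma(2)$}

Here $v=2\pi$ and $p=2$. In terms of the Jacobi theta constants, the Green function is
\[
g_2(z,w)=\log\bigl(yy'\,|\theta_2(z)^4\theta_3(w)^4-\theta_3(z)^4\theta_2(w)^4|\bigr)+c_2 .
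\]
By uniqueness, $g(z,w)=\sum_\sigma g_2(z,\sigma w)$, where $\sigma$ runs over the six cosets of $\Gamma(2)$. Letting $y\to\infty$ and using $\theta_2\theta_3\theta_4=2\eta^3$, we find $c=6c_2+8\log2$.

The function $\lambda=\theta_2^4/\theta_3^4$ satisfies $\lambda'=i\pi\lambda\theta_4^4$. Hence
\[
E(\Gamma(2)z)=\log\bigl(32\pi y^3|\eta(z)|^{12}\bigr)+c_2 .
\]
For $p=2$, the right side of \eqref{eraabe} is $\log4\pi-1$. This gives the second formula.

\section{Trace Vectors from Left Orders}

\subsection{A noncommutative Szeg\H{o} theorem}

Let $\mathcal{M}$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $\mathcal{A}\subset\mathcal{M}$ be a weak$^*$-closed unital subalgebra, and let $\mathbb{E}$ be the trace-preserving expectation onto $\mathcal{A}\cap\mathcal{A}^*$. The algebra $\mathcal{A}$ is \emph{subdiagonal} if $\mathcal{A}+\mathcal{A}^*$ is weak$^*$-dense in $\mathcal{M}$ and $\mathbb{E}$ is multiplicative on $\mathcal{A}$.

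\begin{theorem}[\cite{Ar,La}]\label{tsz}
If $\mathcal{A}$ is subdiagonal and $h\in\mathcal{M}$ is positive, then
\[
\exp\tau(\log h)=\inf\bigl\{\tau(a^*ha)\ \big|\ a\in\mathcal{A},\ \tau(\log|\mathbb{E}(a)|)\geq0\bigr\}.
\]
\end{theorem}

\subsection{The orthonormal basis}

Let $\Gamma$ be torsion-free, let $Z$ be the disjoint union of $\Gamma z_1,\dots,\Gamma z_r$, and let $s=1+p$. Then $H_s$ has dimension $r$. Fix a $\Gamma$-invariant total order on $Z$, for example the lexicographic order coming from a left order on $\Gamma$. For $w\in Z$, let $K_w$ be the closed span of $\{k_{w'}\mid w'<w\}$, and let $\psi_w$ be the projection of $k_w$ onto $K_w^\perp$.

Main Theorem II is the case $r=1$ of the following result.

\begin{theorem}\label{tonb}
We have $\prod_{i=1}^r\|\psi_{z_i}\|^2=\Det G_s(Z)>0$. The vectors $\Psi_w=\psi_w/\|\psi_w\|$ form an orthonormal basis of $H_s$, and $L_s(\gamma)\Psi_w$ is a scalar multiple of $\Psi_{\gamma w}$. For a bounded holomorphic function $F$,
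\[
\langle F\Psi_w,\Psi_{w'}\rangle=0\quad(w'<w),\qquad\langle F\Psi_w,\Psi_w\rangle=F(w).
\]
\end{theorem}
\begin{proof}
Let $\mathcal{M}$ be the commutant of $\Gamma$ on $\ell^2(Z)$, with $\tau=\Tr_\Gamma/r$. Let $\mathcal{A}$ consist of the $a\in\mathcal{M}$ with $\langle a\delta_w,\delta_{w'}\rangle=0$ whenever $w'>w$. This is a weak$^*$-closed algebra. The expectation $\mathbb{E}$ takes the diagonal part, and it is multiplicative on $\mathcal{A}$. The elements of $\mathcal{M}$ supported on a single $\Gamma$-orbit in $Z\times Z$ span a weak$^*$-dense subspace. Each of them lies in $\mathcal{A}$ or $\mathcal{A}^*$, because the order is invariant. So $\mathcal{A}$ is subdiagonal.

Let $a\in\mathcal{A}$ have diagonal entries $a_i$ at $z_i$. Then
\[
\tau(a^*G_s(Z)a)=\frac1r\sum_{i=1}^r\|R_Z^*a\delta_{z_i}\|^2,\qquad R_Z^*a\delta_{z_i}\in a_ik_{z_i}+K_{z_i}.
\]
The component in $K_{z_i}$ can be any finite combination of the $k_{w}$ with $w<z_i$, independently for each $i$. So the infimum in Theorem \ref{tsz} equals
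\[
\inf_{\prod|a_i|\geq1}\ \frac1r\sum_{i=1}^r|a_i|^2\|\psi_{z_i}\|^2=\prod_{i=1}^r\|\psi_{z_i}\|^{2/r}.
\]
This proves the product formula. The product is positive by Theorem \ref{tI}.

As $L_s(\gamma)K_w=K_{\gamma w}$, the vectors $\Psi_w$ are permuted up to scalars. If $w'<w$, then $\Psi_{w'}\in K_w$, so the $\Psi_w$ are orthonormal. Their closed span is a submodule isomorphic to $\ell^2(Z)$. It has dimension $r$, so it is all of $H_s$.

Finally, $K_w^\perp$ is the space of functions vanishing at all $w'<w$, and it is invariant under multiplication by $F$. So $F\Psi_w$ is orthogonal to $\Psi_{w'}$ for $w'<w$, and
\[
\langle F\Psi_w,\Psi_w\rangle=\langle F\Psi_w,k_w\rangle/\|\psi_w\|=F(w).\qedhere
\]
\end{proof}

\begin{remark}
Let $r=1$. Parseval's identity for $k_\zeta$ gives
\[
\sum_{\gamma\in\Gamma}|\Psi(\gamma\zeta)|^2(1-|\gamma\zeta|^2)^s=1\qquad(\zeta\in\D).
\]
So $\Psi$ is both wandering and tracelike in the sense of \cite{J}. It can be computed with an exactly known error. Enumerate $\{\gamma z\mid\gamma<1\}$ as $w_1,w_2,\dots$. Let $\psi^{(N)}$ be the component of $k_z$ orthogonal to $k_{w_1},\dots,k_{w_N}$, which is a ratio of two finite determinants. Then $\psi^{(N)}\to\psi$, and
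\[
\|\psi^{(N)}-\psi\|^2=\|\psi^{(N)}\|^2-\Det G_s(\Gamma z),
\]
where the last term is given by Theorem \ref{tI}.

A group with torsion has no left order. For $PSL(2,\mathbb{Z})$ and weight $13$, Theorem \ref{tonb} gives a basis made of six orbits of $\Gamma(2)$. It does not give a single orbit of the full group.
\end{remark}

\section{The Result on Hermitian Lie Groups}

Let $\mathcal{D}=G/K$ be a bounded symmetric domain of dimension $n$. Let $\Gamma$ be a torsion-free cocompact lattice of $G$, and put $X=\Gamma\backslash\mathcal{D}$. Let $\omega$ be the canonical bundle.

For an integer $m\geq2$, let $\mathcal{H}_m$ be the holomorphic discrete series of square-integrable holomorphic sections of $\omega^m$ on $\mathcal{D}$. For $\omega^m$-valued forms of positive degree, the $\bar\partial$-equation is solvable with $L^2$-bounds \cite[Chapter VIII]{De}. By \cite{At}, the von Neumann dimension of $\mathcal{H}_m$ is therefore $P(m)=\chi(X,\omega^m)$. This is a polynomial with leading term $(\omega^n)\,m^n/n!$, where $(\omega^n)$ is the self-intersection number.

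Choose $p$ such that $\omega^p$ is very ample on $X$, and let $S=H^0(X,\omega^p)$. The resultant $\Res$ is the irreducible polynomial on $S^{n+1}$ that vanishes exactly when $f_0,\dots,f_n$ have a common zero. It is homogeneous of degree $(n+1)p^n(\omega^n)$ \cite[Chapter 3]{GKZ}. For $f=(f_0,\dots,f_n)$, consider the Koszul complex
\[
C^j=\Lambda^j\mathbb{C}^{n+1}\otimes\mathcal{H}_{m+jp},\qquad d^j=\sum_{i=0}^ne_i\wedge T_{f_i}\colon C^j\to C^{j+1}.
\]
The following is an analogue of Cayley's formula for the resultant \cite{GKZ}.

\begin{theorem}\label{tK}
If $\Res(f)\neq0$, the complex is exact, and
\[
\prod_{j=0}^n\Det\bigl(d^j\colon(\ker d^j)^\perp\to\mathrm{im}\,d^j\bigr)^{(-1)^{n-j}}=c\,|\Res(f)| ,
\]
where $c>0$ does not depend on $f$.
\end{theorem}
\begin{proof}
\emph{Exactness.} We follow H\"ormander \cite{Ho}. Let $\|f\|=1$ and $\epsilon=\min_X|f|>0$. Contraction with $\bar f/|f|^2$ is a smooth bundle map $\sigma$ with $d\sigma+\sigma d=1$. Given $\varphi\in C^j$ with $d\varphi=0$, put $\alpha_0=\sigma\varphi$ and $\alpha_k=\sigma\bar\partial\alpha_{k-1}$. Then
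\[
d\alpha_0=\varphi,\qquad d\alpha_k=\bar\partial\alpha_{k-1},\qquad\bar\partial\alpha_n=0 .
\]
Since $\varphi$ is holomorphic, $\|\alpha_k\|\leq C\epsilon^{-N}\|\varphi\|$ for some fixed $C$ and $N$.

Put $\beta_n=0$, and solve $\bar\partial\beta_{k-1}=\alpha_k-d\beta_k$ with $L^2$-bounds for $k=n,\dots,1$. Then $\alpha_0-d\beta_0$ is a holomorphic preimage of $\varphi$, of norm at most $C'\epsilon^{-N}\|\varphi\|$.

\emph{Growth.} Let $\rho(f)$ be the logarithm of the product in the theorem. A change of $f$ of size $O(\epsilon)$ creates a common zero, so $|\Res(f)|\leq C\epsilon$. The bound above therefore gives
\[
|\rho(f)|\leq C\bigl(1+\bigl|\log|\Res(f)|\bigr|\bigr)\qquad\text{for }\|f\|=1 .
\]

\emph{Homogeneity.} We have $\rho(tf)=\rho(f)+q\log|t|$. By exactness,
\[
q=\sum_j(-1)^{n-j}\dim\mathrm{im}\,d^j=\sum_j(-1)^{n+1-j}j\binom{n+1}jP(m+jp)=(n+1)p^n(\omega^n).
\]

\emph{Pluriharmonicity.} Fix $f^0$ with $\Res(f^0)\neq0$, and let $B^j=(\ker d^j(f^0))^\perp$. For $f$ near $f^0$, the map
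\[
M_j(f)\colon B^{j-1}\oplus B^j\to C^j,\qquad(a,b)\mapsto d^{j-1}(f)a+b,
\]
is invertible and holomorphic in $f$. So $\log\Det M_j$ is pluriharmonic. Let $\pi_j$ be the projection from $B^j$ to $(\ker d^j(f))^\perp$. By triangularity,
\[
\Det M_j=\Det d^{j-1}\cdot\Det\pi_{j-1}\cdot\Det\pi_j .
\]
The $\pi_j$ cancel in the alternating product, so $\rho$ is pluriharmonic where $\Res\neq0$.

\emph{Conclusion.} For large $C$, the function $\rho+C\log|\Res|$ is locally bounded above on $S^{n+1}\setminus\{0\}$. So it extends plurisubharmonically. Its $dd^c$ is a closed positive current supported on the irreducible hypersurface $\{\Res=0\}$, hence a multiple of the current of integration \cite[Chapter III]{De}. Thus $\rho-a\log|\Res|$ is pluriharmonic on $S^{n+1}\setminus\{0\}$ for some real $a$. It extends to $0$ by Hartogs' theorem. Under $f\mapsto tf$ it changes by $(1-a)q\log|t|$. Therefore $a=1$ and the function is constant.
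\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} L.~D.~Abreu, A computable wandering and tracelike vector for modular orbits in the Bergman space, arXiv:2609.30014.
\bibitem{Ar} W.~Arveson, Analyticity in operator algebras, Amer. J. Math. 89 (1967).
\bibitem{At} M.~F.~Atiyah, Elliptic operators, discrete groups and von Neumann algebras, Ast\'erisque 32--33 (1976).
\bibitem{BGS} J.-M.~Bismut, H.~Gillet, C.~Soul\'e, Analytic torsion and holomorphic determinant bundles I--III, Comm. Math. Phys. 115 (1988).
\bibitem{Br} R.~Brooks, The spectral geometry of a tower of coverings, J. Differential Geom. 23 (1986).
\bibitem{Bw} L.~G.~Brown, Lidskii's theorem in the type II case, in: Geometric methods in operator algebras, Pitman Res. Notes Math. 123, 1986.
\bibitem{BQ} A.~I.~Bufetov, Y.~Qiu, Determinantal point processes associated with Hilbert spaces of holomorphic functions, Comm. Math. Phys. 351 (2017).
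\bibitem{CFM} A.~Carey, M.~Farber, V.~Mathai, Correspondences, von Neumann algebras and holomorphic $L^2$ torsion, arXiv:dg-ga/9703004.
\bibitem{De} J.-P.~Demailly, Complex analytic and differential geometry, online book, 2012.
\bibitem{DR} N.~Diamantis, L.~Rolen, On a question of Jones on tracelike vectors, cusp forms, and von Neumann algebras, arXiv:2609.39904.
\bibitem{Fa} G.~Faltings, Calculus on arithmetic surfaces, Ann. of Math. 119 (1984).
\bibitem{FK} B.~Fuglede, R.~V.~Kadison, Determinant theory in finite factors, Ann. of Math. 55 (1952).
\bibitem{GKZ} I.~M.~Gelfand, M.~M.~Kapranov, A.~V.~Zelevinsky, Discriminants, resultants, and multidimensional determinants, Birkh\"auser, 1994.
\bibitem{GHJ} F.~Goodman, P.~de la Harpe, V.~F.~R.~Jones, Coxeter graphs and towers of algebras, Springer, 1989.
\bibitem{HL} H.~Helson, D.~Lowdenslager, Prediction theory and Fourier series in several variables, Acta Math. 99 (1958).
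\bibitem{Ho} L.~H\"ormander, Generators for some rings of analytic functions, Bull. Amer. Math. Soc. 73 (1967).
\bibitem{Iw} H.~Iwaniec, Spectral methods of automorphic forms, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{J} V.~F.~R.~Jones, Bergman space zero sets, modular forms, von Neumann algebras and ordered groups, Enseign. Math. 69 (2023).
\bibitem{KL} D.~Kelly-Lyth, Uniform lattice point estimates for co-finite Fuchsian groups, Proc. London Math. Soc. 78 (1999).
\bibitem{La} L.~E.~Labuschagne, A noncommutative Szeg\H{o} theorem for subdiagonal subalgebras of von Neumann algebras, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{LLR} D.~D.~Long, A.~Lubotzky, A.~W.~Reid, Heegaard genus and property $\tau$ for hyperbolic 3-manifolds, J. Topol. 1 (2008).
\bibitem{OA} OpenAI, An isomorphism of the free group factors, preprint, 2026.
\bibitem{Pe} A.~M.~Perelomov, Coherent states for the Lobachevskian plane, Funct. Anal. Appl. 7 (1973).
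\bibitem{Ra} F.~R\u{a}dulescu, The $\Gamma$-equivariant form of the Berezin quantization of the upper half plane, Mem. Amer. Math. Soc. 133 (1998).
\bibitem{Sh} D.~Shlyakhtenko, On the $\mathrm{II}_1$ factors of Fuchsian groups, arXiv:2609.11074.
\bibitem{Y} J.~Yang, Actions of cusp forms on holomorphic discrete series and von Neumann algebras, arXiv:2010.00759.
\end{thebibliography}
\end{document}
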